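\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\bX}{\overline{X}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Self-dual Einstein metrics on pseudoconvex domains]{Self-dual Poincar\'e-Einstein metrics on pseudoconvex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an analogue of the Cheng--Yau theorem for self-dual Einstein metrics: every smooth, strictly pseudoconvex, strictly star-shaped domain in $\mathbb{C}^2$ carries a canonical Poincar\'e-Einstein metric with $W^+=0$. The domain need not have any symmetry or be close to the ball. On a general strictly pseudoconvex surface with an outward holomorphic vector field, the only obstruction to the construction is a rational curve of self-intersection $-1$ or $-2$. The proof solves a global Dirichlet problem for Przanowski's equation. As a by-product, we show that varying the domain realizes every polynomial mode of the linearized theory at the hyperbolic metric.
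\end{abstract}

\maketitle

\section{Introduction}

Suppose $\bX$ is a compact oriented four-manifold with interior $X$ and non-empty boundary $M$, and let $\rho$ be a defining function for $M$, positive in $X$. A metric $g_+$ on $X$ is \emph{Poincar\'e-Einstein} if
\[
Ric(g_+)=-3g_+
\]
and $\rho^2g_+$ extends to a metric on $\bX$, which in this paper is required to be smooth. The induced conformal class on $M$ is the \emph{conformal infinity}. The metric is \emph{anti-self-dual} if $W^+\equiv0$. This convention suits complex surfaces, and reversing the orientation turns such a metric into a self-dual one.

Which conformal manifolds bound such metrics? In a collar there is no obstruction for real analytic data \cite{LeBrun82}, but the global problem is overdetermined. The Atiyah--Patodi--Singer theorem gives one obstruction, which Gursky, McKeown and Tyrrell \cite[Theorem 1.2]{GMT} strengthened under two sign conditions on the conformal infinity. We are concerned here with the other half of the problem, namely existence.

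Hyperbolic manifolds aside, the constructions known to us are of two kinds. The first is perturbative. LeBrun \cite{LeBrun91} found an infinite-dimensional family of deformations of the hyperbolic metric and formulated the \emph{positive frequency conjecture}. It was proved by Biquard \cite{Biquard}: near the round sphere, the conformal classes bounding self-dual Einstein metrics form a submanifold tangent to one half of the modes.

The second kind assumes a Killing field. Pedersen \cite{Pedersen} and Hitchin \cite{Hitchin} used $SU(2)$-symmetry, and Calderbank and Singer \cite{CS} used a torus. The results closest to ours are those of Li--Liu \cite{LiLiu} and Chang--Liu \cite{ChangLiu}, who treat circle-invariant metrics with large boundary data by solving boundary value problems for the Toda equation. There are also degree-theoretic existence results for the full Einstein equation on $B^4$ \cite{Anderson,Loren,MWYZ}, but these do not detect self-duality.

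We prove an existence theorem which assumes neither smallness nor symmetry.

\subsection{Metrics on star-shaped domains}
Our data are complex-analytic.

\begin{definition}
A \emph{star-shaped pair} $(X,\xi)$ consists of a connected, relatively compact domain $X$ in a complex surface, with non-empty, smooth, strictly pseudoconvex boundary $M$, and a holomorphic vector field $\xi$, defined near $\bX$, whose real part points strictly outward along $M$.
\end{definition}

If $\omega$ is the fundamental form of a Hermitian metric on a surface, then $\partial\omega=\tau\wedge\omega$ for a unique $(1,0)$-form $\tau$. The \emph{Lee field} is the $(1,0)$-vector field $\Xi$ defined by $\iota_\Xi\omega=i\bar\tau$.

\begin{theorem}\label{MainThm}
Let $(X,\xi)$ be a star-shaped pair. The following are equivalent.

\vskip.05in
\noindent $(i)$ $X$ contains no smooth compact rational curve of self-intersection $-1$ or $-2$.

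\vskip.05in
\noindent $(ii)$ $X$ carries a Hermitian, anti-self-dual Poincar\'e-Einstein metric whose Lee field is $\xi$ times a smooth nowhere vanishing function.

\vskip.05in
\noindent The metric in $(ii)$ is unique.
\end{theorem}

The field $\xi$ is not required to preserve either the domain or the metric. Taking $\xi$ to be the Euler field $z^1\partial_1+z^2\partial_2$, we obtain metrics on the four-ball:

\begin{corollary}\label{BallCor}
Let $X\subset\mathbb{C}^2$ be a bounded, smooth, strictly pseudoconvex domain along whose boundary the radial vector field points strictly outward. Let $\vartheta$ be a contact form defining the complex tangencies of $M\cong S^3$. Then there is a smooth function $\lambda>0$ on $M$ such that
\[
\big[\,\lambda^2\vartheta^2+|z^1dz^2-z^2dz^1|^2\,\big]
\]
is the conformal infinity of an anti-self-dual Poincar\'e-Einstein metric on $X\cong B^4$.
\end{corollary}

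For example, $X$ may be any smooth strongly convex domain containing the origin. The free datum is thus a real function on $S^3$, subject only to an open condition. Theorem \ref{MainThm} also applies to star-shaped domains in minimal resolutions of quasi-homogeneous singularities without $(-2)$-curves. For cyclic quotient singularities the underlying manifolds are those of \cite{CS}.

\subsection{The Dirichlet problem}
By a \emph{density} we mean an object given in holomorphic coordinates by a function $\phi$, which is multiplied by $|\det(\partial z'/\partial z)|$ on passing to new coordinates $z'$. In $\mathbb{C}^2$ one may simply think of a function. If $\phi>0$ we write $\phi=e^{-\psi/2}$, so that $e^\psi$ is the coefficient of a volume form. A \emph{defining density} is smooth on $\bX$, is positive in $X$, and vanishes exactly to first order on $M$. Put
\[
\cJ[\phi]=\det\begin{pmatrix}\phi&\phi_{\bar k}\\ \phi_j&\phi_{j\bar k}\end{pmatrix},\qquad
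\cL\phi=\xi\phi-\tfrac12(\dv\xi)\phi,\qquad \theta=\xi^1dz^2-\xi^2dz^1,
\]
where $\dv\xi=\partial_j\xi^j$. Here $\cJ$ is Fefferman's Monge--Amp\`ere operator \cite{Fefferman} and $\cL$ is the Lie derivative along $\xi$. Both take densities to densities, and $\cL$ commutes with its conjugate $\overline{\cL}$.

\begin{theorem}\label{PDEThm}
Let $(X,\xi)$ be a star-shaped pair satisfying condition $(i)$ of Theorem \ref{MainThm}. There is a unique defining density $\phi$ with $\cJ[\phi]>0$ on $\bX$ and
\begin{equation}\label{PDE}
\cJ[\phi]=\cL\overline{\cL}\phi .
\end{equation}
The metric of Theorem \ref{MainThm} is $g_+=2g_{j\bar k}\,dz^jd\bar z^k$, where
\begin{equation}\label{metric}
g_{j\bar k}=\psi_{j\bar k}+2e^{\psi}\theta_j\bar\theta_k
=\frac{2}{\phi^2}\big(\phi_j\phi_{\bar k}-\phi\,\phi_{j\bar k}+\theta_j\bar\theta_k\big).
\end{equation}
\end{theorem}

On the unit ball with the Euler field, $\phi=1-|z|^2$ and $g_+$ is the real hyperbolic metric. For comparison, the complete K\"ahler-Einstein metric of Cheng and Yau \cite{CY} comes from the equation $\cJ[\phi]=1$. That equation degenerates at the boundary. Equation (\ref{PDE}) does not, and its solution is smooth up to $M$.

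Locally, (\ref{PDE}) is a form of the equation by which Przanowski \cite{Przanowski} described anti-self-dual Einstein metrics; see also \cite{APV,Hoegner}. The local correspondence is his, and our contribution is the global solution. The main difficulty is that ellipticity is lost wherever $\cL\phi$ vanishes. We overcome it by two Bochner formulas for the Chern Laplacian, one of which makes $\log\cL\phi$ harmonic when $X\subset\mathbb{C}^2$.

\subsection{Deformations of the hyperbolic metric}
To measure the size of the family in Corollary \ref{BallCor}, we use the weighted Weyl tensor $Z=\rho W_{g_+}$ of \cite{GMT}, which is divergence-free for $\rho^2g_+$. Along a family of anti-self-dual Einstein metrics through the hyperbolic metric, its first variation $\dot Z$ is a divergence-free field of anti-self-dual Weyl tensors on the Euclidean ball.

\begin{theorem}\label{LinThm}
Let $\eta$ be a real harmonic polynomial on $\mathbb{C}^2$. For small $t$, let $g_t$ be the metric of Corollary \ref{BallCor} on the perturbation $\{|z|^2<1+t\eta\}$ of the unit ball. Up to a non-zero universal constant, $\dot Z$ is the curvature tensor of K\"ahler type with components $\eta_{j\bar kl\bar m}$. Every polynomial divergence-free field of anti-self-dual Weyl tensors arises in this way.

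Consequently, the metrics of Corollary \ref{BallCor} form an infinite-dimensional family modulo isometry, and some of them have no non-zero Killing field.
\end{theorem}

Thus, to first order, the shape of the domain accounts for the positive frequencies of LeBrun and Biquard. We do not prove the corresponding nonlinear converse, and leave it as a problem:

\begin{question}
Which anti-self-dual Poincar\'e-Einstein metrics on $B^4$ come from star-shaped pairs? Is this true of all those sufficiently close to the hyperbolic metric?
\end{question}

\subsection{Organization of the paper}
Section \ref{GeomSec} translates the geometric problem into (\ref{PDE}). Section \ref{BochnerSec} contains a comparison principle and the Bochner formulas. In Section \ref{ProofSec} we prove Theorems \ref{MainThm} and \ref{PDEThm} and Corollary \ref{BallCor}, assuming a priori estimates that are established in Section \ref{EstSec}. Theorem \ref{LinThm} is proved in Section \ref{LinSec}.

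\section{Przanowski's equation}\label{GeomSec}

From now on $(X,\xi)$ is a star-shaped pair. A Hermitian matrix $g_{j\bar k}$ has fundamental form $\omega=ig_{j\bar k}dz^j\wedge d\bar z^k$, and norms of complex tensors are computed with $g_{j\bar k}$ and its inverse. For $\phi=e^{-\psi/2}$, let $D=\xi\psi+\dv\xi$ and $N=\psi_{j\bar k}\xi^j\bar\xi^k$. Then
\begin{equation}\label{dict}
\cJ[\phi]=\tfrac14\phi^3\det(\psi_{j\bar k}),\qquad \cL\phi=-\tfrac12D\phi,\qquad
\cL\overline{\cL}\phi=\tfrac14\big(|D|^2-2N\big)\phi .
\end{equation}
For every Hermitian $2\times2$ matrix $A$,
\begin{equation}\label{rankone}
\det(A_{j\bar k}+t\theta_j\bar\theta_k)=\det A+tA_{j\bar k}\xi^j\bar\xi^k .
\end{equation}
Hence (\ref{PDE}) is equivalent to $\det g=e^\psi|D|^2$, with $g$ as in (\ref{metric}). In coordinates where $\xi$ is a coordinate field, this is Przanowski's equation. We need the following global form of his correspondence.

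\begin{proposition}\label{GeomProp}
A metric on $X$ has the properties in Theorem \ref{MainThm}$(ii)$ if and only if it is given by (\ref{metric}), where $\phi$ is a defining density solving (\ref{PDE}) and $(g_{j\bar k})>0$ in $X$.
\end{proposition}

\begin{proof}
For any Hermitian metric, choose locally a $(2,0)$-form $\Omega$ with $2\Omega\wedge\overline\Omega=\omega^2$. Then $\omega_1=\omega$ and $\omega_2+i\omega_3=2\Omega$ define an orthogonal frame of $\Lambda^+$ of constant length. We recall two standard facts \cite{AHS,FKP}. The Levi-Civita connection on $\Lambda^+$ is given by the unique one-forms $a_1,a_2,a_3$ satisfying
\begin{equation}\label{LC}
d\omega_1=\omega_2\wedge a_3-\omega_3\wedge a_2\quad\text{and its cyclic permutations.}
\end{equation}
The metric is anti-self-dual with $Ric=-3g$ if and only if
\begin{equation}\label{curv}
\omega_1=da_1+a_2\wedge a_3\quad\text{and its cyclic permutations.}
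\end{equation}
(The normalization can be checked on the hyperbolic ball.) Note that (\ref{curv}) implies (\ref{LC}) by differentiation. With $a=a_1$ and $2b=a_2+ia_3$, the two systems become
\begin{align}
d\omega&=4\im(\overline\Omega\wedge b),& d\Omega&=i\omega\wedge b-ia\wedge\Omega,\label{LC2}\\
\omega&=da+2ib\wedge\bar b,& \Omega&=db+ia\wedge b.\label{curv2}
\end{align}
Since $d\Omega$ has type $(2,1)$, (\ref{LC2}) shows that $b$ has type $(1,0)$, and then that $\bar\tau\wedge\omega=-2i\overline\Omega\wedge b$. Contracting $\omega^2=2\Omega\wedge\overline\Omega$ with $\Xi$ gives
\begin{equation}\label{Lee}
\iota_\Xi\Omega=2b .
\end{equation}

Suppose first that $\phi$ is as in the statement, and put
\begin{equation}\label{ab}
a=\tfrac i2(\bar\partial-\partial)\psi,\qquad b=e^{\psi/2}\theta .
\end{equation}
The forms defined by (\ref{curv2}) are the fundamental form of (\ref{metric}) and $\Omega=e^{\psi/2}D\,dz^1\wedge dz^2$. The equation $\det g=e^\psi|D|^2$ says exactly that $2\Omega\wedge\overline\Omega=\omega^2$. So the metric is anti-self-dual and Einstein, and $\Xi=2\xi/D$ by (\ref{Lee}). By (\ref{metric}), $\phi^2g$ is smooth up to $M$. It is positive there because $\theta(\xi)=0$, $\theta\neq0$ and $\xi\phi\ne0$ on $M$.

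Conversely, suppose $g$ is as in Theorem \ref{MainThm}$(ii)$, with $\Xi=\lambda\xi$. In each chart, choose the phase of $\Omega$ so that $\lambda\Omega=2e^{\psi/2}dz^1\wedge dz^2$ with $\psi$ real. This defines a positive density $\phi=e^{-\psi/2}$, and $b=e^{\psi/2}\theta$ by (\ref{Lee}). The $(1,1)$-part of $db+ia\wedge b$ vanishes, which forces $a$ to be as in (\ref{ab}) on the dense set where $\xi\neq0$, hence everywhere. Thus (\ref{metric}) and (\ref{PDE}) hold.

It remains to see that $\phi$ is a defining density. We have $|\tau|^2=4N/|D|^2=4e^\psi|\theta|^2$. If $\bar g=\rho^2g$ has Lee form $\tau_0$, then $\tau=\tau_0-2\partial\log\rho$. Near $M$ we therefore have
\[
\phi^2=\frac{4\rho^2|\theta|_{\bar g}^2}{|\rho\tau_0-2\partial\rho|^2_{\bar g}},
\]
which is $\rho^2$ times a smooth positive function.
\end{proof}

Condition $(i)$ will be used only through the next lemma.

\begin{lemma}\label{AmpleLemma}
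If Theorem \ref{MainThm}$(i)$ holds, there is a smooth positive density $\phi_*=e^{-\psi_*/2}$ on $\bX$ such that $\chi_{j\bar k}=(\psi_*)_{j\bar k}$ is positive definite.
\end{lemma}

\begin{proof}
Apply Grauert's theorems \cite{Grauert} to a slightly larger strictly pseudoconvex domain. Its compact curves lie in $X$, are finite in number, and have negative self-intersection. Away from their union $\mathcal{E}$, global holomorphic functions provide local coordinates.

By adjunction and $(i)$, each irreducible curve $C$ has $K\cdot C=2p_a(C)-2-C^2>0$. So the canonical bundle $K$ is ample on $\mathcal{E}$, and it has a metric with positive curvature in a neighborhood of $\mathcal{E}$ (see \cite[Proposition 3.3]{DP}). Extend this metric from a smaller neighborhood to $\bX$, and add to its weight a large multiple of $\sum|f_\nu|^2$ for finitely many suitable holomorphic functions $f_\nu$.
\end{proof}

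\section{A comparison principle and two Bochner formulas}\label{BochnerSec}

For the continuity method we need a larger class of equations. Given a constant $c\ge0$ and a real function $F\in C^\infty(\bX)$, consider
\begin{equation}\label{twisted}
\cJ[\phi]=e^F\cQ_c\phi,\qquad \cQ_c=\big(\cL-\tfrac c2\big)\big(\overline{\cL}-\tfrac c2\big).
\end{equation}
We extend the earlier notation by setting
\[
D=\xi\psi+\dv\xi+c,\qquad E=e^{\psi+F},\qquad g_{j\bar k}=\psi_{j\bar k}+2E\theta_j\bar\theta_k,\qquad \beta=\xi F-c.
\]
As in (\ref{dict}) and (\ref{rankone}),
\begin{equation}\label{detform}
4\phi^{-3}\big(\cJ[\phi]-e^F\cQ_c\phi\big)=\det g-E|D|^2 .
\end{equation}
By a \emph{solution} we mean a defining density satisfying (\ref{twisted}) with $g>0$ in $X$. For a solution, $D$ has no zeros.

A defining density is \emph{admissible} if $\cJ[\phi]>0$ on $\bX$. On $M$ this inequality is automatic, since there $\cJ[\phi]$ is the Levi form of $-\phi$ evaluated on $\phi_2\partial_1-\phi_1\partial_2$. If $\phi$ is admissible, then $\psi_{j\bar k}$ has positive determinant in $X$ and a positive eigenvalue near $M$, so it is positive definite.

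\begin{lemma}\label{CompLemma}
Let $\phi$ be a solution and $\tilde\phi$ a defining density.

\vskip.05in
\noindent $(i)$ If $\tilde\phi$ is admissible and $\cJ[\tilde\phi]\ge e^F\cQ_c\tilde\phi$ on $\bX$, then $\phi\le\tilde\phi$.

\vskip.05in
\noindent $(ii)$ If $\cQ_c\tilde\phi>0$ and $\cJ[\tilde\phi]\le e^F\cQ_c\tilde\phi$ on $\bX$, then $\phi\ge\tilde\phi$.

\vskip.05in
\noindent In particular, if an admissible solution exists, it is the only solution.
\end{lemma}

\begin{proof}
The quotient $u=\phi/\tilde\phi$ is smooth and positive on $\bX$. Suppose in $(i)$ that $\max u>1$, and replace $\tilde\phi$ by $(\max u)\tilde\phi$. Since $\cJ$ is cubic and $\cQ_c$ is linear, the differential inequality becomes strict, and now $u$ attains its maximum $1$ at some point $x$.

If $x\in X$, the two densities have the same $E$ and $D$ at $x$, and $g\ge\tilde g>0$ there. By (\ref{detform}), $\det g\ge\det\tilde g>E|D|^2$, a contradiction. If $x\in M$, then $\cJ[\phi]=\cJ[\tilde\phi]$ at $x$, and $du=-\lambda\,d\tilde\phi$ with $\lambda\ge0$. Hence $\cQ_c\phi=\cQ_c\tilde\phi-2\lambda|\xi\tilde\phi|^2\le\cQ_c\tilde\phi$, which gives the contradiction $\cJ[\phi]>e^F\cQ_c\phi$.

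For $(ii)$, argue in the same way at a minimum of $u$. At an interior point use $0<g\le\tilde g$.
\end{proof}

For a solution, let $\Delta=g^{j\bar k}\partial_j\partial_{\bar k}$ be the Chern Laplacian and let $f=2N/|D|^2$.

\begin{lemma}\label{DLemma}
Every solution satisfies
\begin{gather}
f=2E|\theta|^2,\qquad \det(\psi_{j\bar k})=(1-f)\det g,\qquad \Delta\psi=2-f,\label{fids}\\
\Delta D-\Big(\frac{\xi}{D}+\frac{\bar\xi}{\overline D}\Big)D=(1-f)(D+\beta),\label{Deq}\\
\Delta\log D=1-\frac f2+(1-f)\frac{\beta}{D}.\label{logD}
\end{gather}
\end{lemma}

\begin{proof}
The identities (\ref{fids}) follow from (\ref{rankone}) and $|\theta|^2=N/\det g$. The zeros of $\xi$ are nowhere dense, so for the rest we may use \emph{adapted coordinates} $(z,w)$, in which $\xi=\partial_w$. Then $\theta=-dz$, $D=\psi_w+c$, $D_{\bar k}=g_{w\bar k}$, $N=g_{w\bar w}$ and $E_w=(D+\beta)E$. The Lie derivative of $g$ is
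\begin{equation}\label{Lieg}
(\cL_\xi g)_{j\bar k}=\partial_wg_{j\bar k}=D_{j\bar k}+2E(D+\beta)\theta_j\bar\theta_k .
\end{equation}
Differentiating $\log\det g=\log E+\log|D|^2$ gives
\begin{equation}\label{once}
g^{j\bar k}\partial_wg_{j\bar k}=D+\beta+\partial_w\log|D|^2 .
\end{equation}
The left side equals $\Delta D+f(D+\beta)$, and $\partial_w\log|D|^2=D_w/D+D_{\bar w}/\overline D$. This proves (\ref{Deq}). Since $g^{j\bar k}D_jD_{\bar k}=D_w$ and $D_{\bar w}/\overline D=fD/2$, we also obtain (\ref{logD}).
\end{proof}

The second Bochner formula shows that admissibility cannot be lost in a limit.

\begin{lemma}\label{fLemma}
A solution for which $\psi$ is plurisubharmonic is admissible.
\end{lemma}

\begin{proof}
By (\ref{fids}) we have $f\le1$, and we must show that $f<1$. This holds near $M$. Near a point where $f=1$ we have $N>0$, so adapted coordinates are available. Adding a multiple of $z$ to $w$, we may arrange that $g_{z\bar w}=0$ at any given point.

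Write $B=\partial_wg$ and $y=\partial_w\log f$. We have
\[
\partial_w\partial_{\bar w}g_{j\bar k}=N_{j\bar k}+2E\big(|D+\beta|^2+N+\beta_{\bar w}\big)\theta_j\bar\theta_k .
\]
Applying $\partial_{\bar w}$ to (\ref{once}) therefore gives
\[
\Delta N=|B|^2+(1-f)(N+\beta_{\bar w})-f|D+\beta|^2+\partial_w\partial_{\bar w}\log|D|^2 .
\]
The last term equals $\re\partial_w(f\overline D)=f\re(y\overline D)+fN$. Moreover $B_{j\bar w}=N_j$, and (\ref{once}) gives $B_{z\bar z}/g_{z\bar z}=D+\beta-y$. Hence
\[
|B|^2\ge|D+\beta-y|^2+|\partial N|^2/N .
\]
Combining these facts with (\ref{logD}), we find
\begin{align*}
N\Delta\log f\ \ge\ &(1-f)\Big(|D+\beta|^2+\beta_{\bar w}-N-2N\re\frac\beta D\Big)\\
&-2\re\big(\bar y(D+\beta)\big)+f\re(y\overline D).
\end{align*}
So, locally, $\Delta\log f\ge-C(|\log f|+|\nabla\log f|)$. By the strong maximum principle the closed set $\{f=1\}$ is open. As $X$ is connected, this set is empty.
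\end{proof}

\section{The proof of Theorems \ref{MainThm} and \ref{PDEThm}}\label{ProofSec}

Assume condition $(i)$ of Theorem \ref{MainThm}, and let $\phi_*$ and $\chi$ be as in Lemma \ref{AmpleLemma}. Choose the defining function $\rho$ so that $-\rho$ is plurisubharmonic on $\bX$. To do so, compose a strictly plurisubharmonic defining function near $M$ with a convex function, making it constant away from $M$. Set
\[
\phi_0=\rho\phi_*=e^{-\psi_0/2},\qquad h=\rho^{-2}\chi .
\]
Then $\phi_0$ is admissible, and
\begin{equation}\label{ref}
C^{-1}h_{j\bar k}\le(\psi_0)_{j\bar k}+e^{\psi_0}\theta_j\bar\theta_k\le Ch_{j\bar k},
\end{equation}
because $\rho^2$ times the middle expression is smooth and positive definite on $\bX$. The existence proof rests on the following estimates.

\begin{proposition}\label{EstProp}
Let $(c_s,F_s)$, $0\le s\le1$, be a smooth path of parameters. Suppose there is a defining density $\phi_1$ with $\cQ_{c_s}\phi_1>0$ on $\bX$ for all $s$. Then all admissible solutions for these parameters satisfy
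\[
C^{-1}\phi_0\le\phi\le C\phi_0,\qquad C^{-1}h\le g\le Ch,\qquad \|\phi\|_{C^k(\bX)}\le C_k\quad(k\ge0),
\]
with constants independent of $s$.
\end{proposition}

We postpone the proof to Section \ref{EstSec} and first draw the consequences.

\begin{corollary}\label{ContCor}
In the setting of Proposition \ref{EstProp}, if there is an admissible solution for $s=0$, then there is one for $s=1$.
\end{corollary}

\begin{proof}
By Proposition \ref{EstProp}, a sequence of admissible solutions subconverges smoothly to a solution with $\psi$ plurisubharmonic. The limit is admissible by Lemma \ref{fLemma}. So the set of solvable $s$ is closed.

For openness, let $\mathcal{F}'$ be the linearization of $\cJ-e^F\cQ_c$ at an admissible solution $\phi$. By (\ref{detform}), its second order coefficients are $-\frac12$ times the cofactors of $\phi^2g$. Hence $-\mathcal{F}'$ is uniformly elliptic on $\bX$. By homogeneity, $\mathcal{F}'\phi=2\cJ[\phi]>0$.

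Suppose $\mathcal{F}'u=0$ with $u|_M=0$ and $u\not\equiv0$. We may assume that $m=\max u/\phi>0$. Then $m\phi-u$ is a non-negative strict supersolution of $-\mathcal{F}'$. The strong maximum principle and Hopf's lemma give $(m\phi-u)/\phi>0$ on $\bX$, contrary to the choice of $m$.

The Dirichlet problem for $\mathcal{F}'$ has index zero, so it is invertible from $C^{2,\alpha}$ to $C^\alpha$. The implicit function theorem and elliptic regularity give smooth solutions for nearby $s$. They are admissible defining densities, since this is an open condition in $C^2$.
\end{proof}

\begin{proof}[The proof of Theorems \ref{MainThm} and \ref{PDEThm}]
Assume $(i)$. We have
\[
\cQ_c\phi_0=\cQ_0\phi_0-c\re\cL\phi_0+\tfrac14c^2\phi_0,
\]
and $\re\cL\phi_0<0$ near $M$ because $\re\xi$ points outward. So $\cQ_{c_0}\phi_0>0$ on $\bX$ for some large $c_0$. Define $F_0$ by $e^{F_0}=\cJ[\phi_0]/\cQ_{c_0}\phi_0$. Then $\phi_0$ is an admissible solution for $(c_0,F_0)$. Corollary \ref{ContCor}, applied to the path $(c_0,(1-s)F_0)$ with $\phi_1=\phi_0$, gives an admissible solution $\varphi$ for $(c_0,0)$.

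For this solution $\beta=-c_0$. By (\ref{Deq}), the function $u=\re D-c_0$ satisfies
\[
\Delta u-\Big(\frac\xi D+\frac{\bar\xi}{\overline D}\Big)u=(1-f)u,\qquad f<1 .
\]
It tends to $+\infty$ at $M$, so it is positive by the strong maximum principle. Since $\re\cL\varphi=-\frac12u\varphi$, we conclude that $\re\cL\varphi<0$ on $\bX$.

\begin{claim}\label{BarrierClaim}
There is a defining density $\phi_1$ with $\cQ_c\phi_1>0$ on $\bX$ for all $c\in[0,c_0]$.
\end{claim}

Granting the claim, we apply Corollary \ref{ContCor} to the path $((1-s)c_0,0)$ and obtain an admissible solution of (\ref{PDE}). By Lemma \ref{CompLemma} it is the only solution with $g>0$. Together with Proposition \ref{GeomProp}, this proves Theorem \ref{PDEThm}, the implication $(i)\Rightarrow(ii)$, and uniqueness.

Conversely, assume $(ii)$, so that the metric has the form (\ref{metric}). Let $C$ be a smooth compact rational curve with $C^2<0$. Its normal bundle has no non-zero holomorphic sections, so $\xi$ is tangent to $C$ and $\theta$ vanishes on $TC$. Therefore
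\[
0<\int_C\omega=\int_Ci\partial\bar\partial\psi=2\pi K\cdot C=2\pi(-2-C^2),
\]
and $C^2\le-3$.
\end{proof}

\begin{proof}[The proof of Claim \ref{BarrierClaim}]
We average along the complex flow $\Phi_t$ of $\xi$ against a subharmonic kernel. Choose an integer $n\ge3$ and $\delta>0$ such that, for all $t\neq0$ in the sector $\Sigma=\{|\arg t|\le\pi/n\}$,
\begin{equation}\label{contract}
2\re(t\cL\varphi)<-\delta|t|\varphi\quad\text{on }\bX .
\end{equation}
In particular $\re(t\xi)$ points outward, so $\Phi_{-t}$ maps $\bX$ injectively into $X$. For $s\ge0$ let $X_s=\Phi_{-s}(\bX)$, and let $A=\bigcap_sX_s$.

Take $\zeta_0\in C_c^\infty(X)$ with $0\le\zeta_0\le1$ and $\zeta_0=1$ on $X_1$. Let $\sigma_t$ be the push-forward of the density $\zeta_0\varphi$ by $\Phi_{-t}$, extended by zero. It is smooth in $(t,x)$, and by (\ref{contract})
\[
\partial_t\sigma_t=\cL\sigma_t,\qquad\partial_{\bar t}\sigma_t=\overline{\cL}\sigma_t,\qquad0\le\sigma_t\le e^{-\delta|t|}\varphi .
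\]
Let $t$ lie in the smaller sector $\Sigma'=\{|\arg t|\le\pi/2n\}$. Then $t-\frac12\re t\in\Sigma$, so $\sigma_t$ is supported in $X_{(\re t)/2}$. Also $s-1-t\in\Sigma$ for large $s$, so $A\subset\Phi_{-t}(X_1)$ and $\sigma_t>0$ on $A$.

Let $\kappa$ be a smooth convex function which vanishes on $(-\infty,1]$, has $\kappa''>0$ on $(1,2)$, and is affine on $[2,\infty)$. Put $H(t)=\kappa(\re t^n)$ on $\Sigma'$ and $H=0$ elsewhere. Then $H$ is smooth, and $H$, $\re H_t$ and $H_{t\bar t}$ are non-negative. Let $\zeta\ge0$ be a smooth function equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For $R\ge2$ define
\[
\phi_a=\int_{\Sigma'}\zeta(\re t-R)H(t)\,\sigma_t\,dA(t).
\]
This is a smooth non-negative density with compact support in $X$. Integrating by parts in $t$ turns $\cQ_c$ into $(\partial_t+\frac c2)(\partial_{\bar t}+\frac c2)$ acting on the kernel. The derivatives of $H$ grow polynomially, so for $c\in[0,c_0]$ and some $p$,
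\[
\cQ_c\phi_a\ge\int_{\Sigma'\cap\{\re t\le2\}}H_{t\bar t}\,\sigma_t\,dA(t)-CR^pe^{-\delta R}\,\mathbf{1}_{X_{R/2}}\,\varphi .
\]
The integral is independent of $R$, non-negative, continuous, and positive on $A$. Hence it is positive on $X_{s_0}$ for some $s_0$. For large $R$ we get $\cQ_c\phi_a\ge0$ on $\bX$, with strict inequality on $X_{s_0}$.

On $\bX\setminus A$, let $T$ be the time that the real flow takes to reach $M$. It is smooth, it is a defining function near $M$, and $(\xi+\bar\xi)T=-1$, so that $|\xi T|\ge\frac12$. The set $\{T\le s_0\}$ is compact and contains $\bX\setminus X_{s_0}$. Let $\phi_b$ be a defining density equal to $(e^{\Lambda T}-1)\phi_*$ near this set. On it,
\[
\cQ_c\phi_b\ge\big(\tfrac14\Lambda^2-C\Lambda-C\big)e^{\Lambda T}\phi_*>0
\]
if $\Lambda$ is large. For small $\epsilon>0$, the density $\phi_1=\phi_a+\epsilon\phi_b$ has the required property.
\end{proof}

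\begin{proof}[The proof of Corollary \ref{BallCor}]
A domain in $\mathbb{C}^2$ contains no compact curves, so Theorem \ref{PDEThm} applies with the Euler field. By (\ref{metric}), the restriction of $\phi^2g_+$ to $TM$ is $4(\im\partial\phi)^2+4|\theta|^2$. The form $\im\partial\phi|_{TM}$ is a nowhere vanishing multiple of $\vartheta$.
\end{proof}

\section{A priori estimates}\label{EstSec}

In this section we prove Proposition \ref{EstProp}. Let $\phi$ be an admissible solution, so that $0\le f<1$ and $0<\psi_{j\bar k}\le g_{j\bar k}$. Constants depend only on the fixed data. We work with the functions
\[
v=\psi-\psi_0,\qquad P=\log|\rho D|^2-v,\qquad S=\tr_gh,
\]
all of which are smooth on $\bX$.

\subsection{The zeroth order estimate}
For large $\Lambda$ and small $\epsilon$, Lemma \ref{CompLemma}$(i)$ applies to $\Lambda\phi_0$ and Lemma \ref{CompLemma}$(ii)$ applies to $\epsilon\phi_1$. Thus $\epsilon\phi_1\le\phi\le\Lambda\phi_0$, and
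\begin{equation}\label{C0}
|v|\le C\quad\text{on }\bX .
\end{equation}
On $M$ we have
\[
\rho D=-2\xi\rho,\qquad \rho^2g_{j\bar k}=2\rho_j\rho_{\bar k}+2e^{v+F+\psi_*}\theta_j\bar\theta_k .
\]
Therefore $|P|$ and $S$ are bounded on $M$. Also, (\ref{fids}), (\ref{ref}) and (\ref{C0}) give an $\epsilon_0>0$ such that
\begin{equation}\label{Lapv}
\Delta v\le C-\epsilon_0S,\qquad|\Delta v|\le C(1+S).
\end{equation}

\subsection{Two-sided bounds for $D$}
We show that
\begin{equation}\label{Dbound}
C^{-1}\le\rho|D|\le C .
\end{equation}
Given $x\in X$, let $U(t)=v(\Phi_{rt}(x))$ for $|t|\le1$, where $r$ is a fixed small multiple of $\rho(x)$. Since $0\le N\le\frac12|D|^2$ and $|D-\xi v|\le C/\rho$,
\[
|U|\le C,\qquad-C\le U_{t\bar t}\le|U_t|^2+C .
\]
These inequalities imply a bound for $|U_t(0)|$. If not, there is a sequence $U_\nu$ of such functions with $m_\nu=\max(1-|t|)|\partial_tU_\nu|\to\infty$. Let the maximum be attained at $t_\nu$, and let $\lambda_\nu=|\partial_tU_\nu(t_\nu)|$. On $\{|t|\le m_\nu/2\}$ the functions $U_\nu(t_\nu+t/\lambda_\nu)$ are bounded and have bounded gradient and Laplacian. A subsequence converges in $C^1_{loc}$ to a bounded subharmonic function on $\mathbb{C}$ with non-zero gradient at the origin, which is impossible. This proves the upper bound in (\ref{Dbound}).

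For the lower bound, the arithmetic-geometric mean inequality and the equation give
\begin{equation}\label{AMGM}
S^2\ge\frac{4\det h}{\det g}\ge\frac{1}{C|\rho D|^2}.
\end{equation}
In particular $1/|D|\le CS$. Since $P=\log|D|^2-(\psi-\psi_*)$, Lemma \ref{DLemma} yields
\begin{equation}\label{LapP}
\Delta P=\tr_g\chi+2(1-f)\re\frac\beta D,\qquad\text{so}\qquad|\Delta P|\le CS .
\end{equation}
For a large constant $\Lambda$, (\ref{Lapv}) and (\ref{LapP}) give $\Delta(P+\Lambda v)\le C-S$. At an interior minimum of $P+\Lambda v$ we thus have $S\le C$, and hence $P\ge-C$ by (\ref{AMGM}). Since $P$ is bounded on $M$, it follows that $P\ge-C$ everywhere. This proves (\ref{Dbound}), and also $|P|\le C$.

\subsection{The second order estimate}
We apply the Chern--Lu inequality \cite{Lu}. The curvature term in it is not bounded a priori, but it turns out to be a Lie derivative up to controllable errors. A similar cancellation is familiar from K\"ahler--Ricci solitons \cite{Zhu}.

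Write $O(x)$ for a tensor whose $g$-norm is at most $Cx$. Let $q$ be a local branch of $\log D$, and put $\gamma=1+\beta/D$. Then $|\bar\partial q|^2=f/2<1$. By (\ref{Dbound}), $\gamma=O(1)$ and $\bar\partial\gamma=O(1+S)$.

In adapted coordinates,
\[
\partial_wg_{z\bar z}-\partial_zg_{w\bar z}=2E(D+\beta),\qquad\partial_wg_{z\bar w}-\partial_zg_{w\bar w}=0 .
\]
Comparing with $\partial_jg_{l\bar m}-\partial_lg_{j\bar m}=\tau_jg_{l\bar m}-\tau_lg_{j\bar m}$, we find $\tau=2\gamma\,\partial\bar q$. Hence
\begin{equation}\label{dtau}
\tau_{l\bar m}:=\partial_{\bar m}\tau_l=2\gamma\,\bar q_{l\bar m}+O(1+S).
\end{equation}
The Chern curvature $R_{j\bar kl\bar m}=-g_{p\bar m}\partial_{\bar k}(g^{p\bar n}\partial_jg_{l\bar n})$ satisfies
\[
R_{j\bar kl\bar m}-R_{l\bar kj\bar m}=\tau_{l\bar k}g_{j\bar m}-\tau_{j\bar k}g_{l\bar m}.
\]
Using this identity and its conjugate, we obtain
\[
\mathcal{K}_{l\bar m}:=g^{j\bar k}R_{j\bar kl\bar m}
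=-(\log\det g)_{l\bar m}+\tau_{l\bar m}+\overline{\tau_{m\bar l}}-(g^{j\bar k}\tau_{j\bar k})g_{l\bar m}.
\]
Now $\log\det g=\psi+F+q+\bar q$, and $\Delta q$ is bounded by (\ref{logD}). So (\ref{dtau}) gives
\[
\mathcal{K}_{l\bar m}=(2\bar\gamma-1)q_{l\bar m}+(2\gamma-1)\bar q_{l\bar m}+O(1+S).
\]
On the other hand, by (\ref{Lieg}),
\[
q_{l\bar m}=D^{-1}(\cL_\xi g)_{l\bar m}-2\gamma E\theta_l\bar\theta_m-q_lq_{\bar m}
=D^{-1}(\cL_\xi g)_{l\bar m}+O(1+|\partial q|).
\]

Let $\langle\cdot,\cdot\rangle$ be the bilinear pairing of $(1,1)$-tensors given by $g$. Then $\langle\cL_\xi g,h\rangle=-\xi S+\tr_g\cL_\xi h$. We have $|\xi/D|<1$, and $|\cL_\xi h|_h\le C/\rho\le C|D|$. Therefore
\[
|\langle\mathcal{K},h\rangle|\le CS\big(1+S+|\partial q|+|\partial\log S|\big).
\]
The Chern curvature of $h=\rho^{-2}\chi$ is bounded with respect to $h$. The Chern--Lu inequality, that is, the Bochner formula for the identity as a holomorphic section of $(T^*X,g)\otimes(TX,h)$, then reads
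\[
\Delta\log S\ge S^{-1}\langle\mathcal{K},h\rangle-CS .
\]
Finally, $\partial q=\partial P+\partial v-2\partial\log\rho-\partial\bar q$, and $|\partial\log\rho|^2\le CS$. Altogether,
\begin{equation}\label{CL}
\Delta\log S\ge-C\big(1+S+|\partial P|+|\partial v|+|\partial\log S|\big).
\end{equation}

Consider $\Theta=\log S-\Lambda v+v^2+P^2$. At an interior maximum of $\Theta$ we have $\partial\log S=(\Lambda-2v)\partial v-2P\partial P$. By (\ref{Lapv}), (\ref{LapP}) and (\ref{CL}), at that point
\begin{align*}
0\ge\Delta\Theta&\ge(\epsilon_0\Lambda-C)S+2|\partial v|^2+2|\partial P|^2-C(1+\Lambda)\big(1+|\partial v|+|\partial P|\big)\\
&\ge(\epsilon_0\Lambda-C)S-C(1+\Lambda)^2,
\end{align*}
where $C$ does not depend on $\Lambda$. Taking $\Lambda$ large bounds $S$ at the maximum point. Since $S$ is also bounded on $M$, it is bounded on $\bX$. By (\ref{Dbound}) we have $\det g\le C\det h$, and we conclude that
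\begin{equation}\label{C2}
C^{-1}h\le g\le Ch .
\end{equation}

\subsection{Higher order estimates}
Derivatives and H\"older norms now refer to a fixed finite atlas. Given $x\in X$, dilate to unit size a coordinate ball about $x$ whose radius is a small multiple of $\rho(x)$. By (\ref{C0}) and (\ref{C2}), $v$ and $v_{j\bar k}$ are bounded in the new coordinates. So $v$ is bounded in $C^{1,1/2}$ on a smaller ball. By (\ref{Dbound}), the equation takes the form
\[
\det(A_{j\bar k}+v_{j\bar k})=e^G,\qquad A_{j\bar k}+v_{j\bar k}>0,
\]
with $A$ and $G$ bounded in $C^{1/2}$. For such an equation, bounds on $v$ and on its Laplacian imply an interior $C^{2,\alpha}$ bound for some $\alpha>0$; this is the local form of \cite[Theorem 1.1]{TWWY}. Schauder estimates then give
\begin{equation}\label{scaled}
\rho^k|\nabla^kv|\le C_k\qquad(k\ge0).
\end{equation}
In particular $\nabla\phi$ is bounded.

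To reach the boundary, we write the equation in linear form. Let
\[
g^0_{j\bar k}=2\phi_j\phi_{\bar k}+2e^F\theta_j\bar\theta_k,\qquad b=\dv\xi+c .
\]
Then $\phi^2g_{j\bar k}=g^0_{j\bar k}-2\phi\,\phi_{j\bar k}$ and $\det g^0=4e^F|\xi\phi|^2$, while the equation says that $\det(\phi^2g)=e^F|2\xi\phi-b\phi|^2$. Subtracting the two determinants and dividing by $\phi$, we obtain
\begin{equation}\label{linear}
a^{j\bar k}\phi_{j\bar k}=e^F\big(4\re(\bar b\,\xi\phi)-|b|^2\phi\big),
\end{equation}
where $a^{j\bar k}$ is the cofactor matrix of $\phi^2g+g^0$. By (\ref{C2}) and the gradient bound, this equation is uniformly elliptic, with bounded coefficients and bounded right side.

Krylov's boundary estimate \cite[Theorem 9.31]{GT} applies to solutions of such equations that vanish on the boundary. After flattening $M$, it shows that the oscillation of $\phi/\rho$, and hence of $v$, is at most $Cr^{2\alpha}$ on half-balls of radius $r$ centered on $M$, for some $\alpha>0$. Interpolating with (\ref{scaled}) gives
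\[
\rho^k|\nabla^kv|\le C\rho^\alpha\qquad(k=1,2,3).
\]
Thus $v$, $\rho\nabla v$ and $\rho^2\nabla^2v$ are bounded in $C^\alpha(\bX)$, and so are $\nabla\phi$ and $\phi\nabla^2\phi$. The coefficients and the right side of (\ref{linear}) are therefore bounded in $C^\alpha(\bX)$, and the Schauder estimates bound $\phi$ in $C^{2,\alpha}(\bX)$.

Equation (\ref{twisted}) has smooth coefficients and zero boundary values, and by (\ref{C2}) it is uniformly elliptic at $\phi$. Differentiating it and applying the Schauder estimates repeatedly bounds all higher derivatives. This completes the proof of Proposition \ref{EstProp}. \qed

\section{The linearization at the hyperbolic metric}\label{LinSec}

\begin{proof}[The proof of Theorem \ref{LinThm}]
Let $\xi$ be the Euler field, so that $\cL=\xi-1$. At $\phi=1-|z|^2$ the linearization of $\cJ$ is
\[
u\mapsto-\sum_ju_{j\bar j}+z^j\bar z^ku_{j\bar k}-(\xi+\bar\xi)u+u=-\sum_ju_{j\bar j}+\cL\overline{\cL}u .
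\]
So the linearization of (\ref{PDE}) is the Euclidean Laplace equation. Pull the perturbed domains back to the ball and apply the implicit function theorem. We find that the solution $\phi_t$ depends smoothly on $t$, and that $\dot\phi$ is harmonic with boundary values $\eta$. Hence $\dot\phi=\eta$.

By linearity we may assume that $\eta$ is homogeneous, of degree $d+4$. The metric $\bar g_t=\phi_t^2g_t$ is flat at $t=0$, and by (\ref{metric})
\[
\dot{\bar g}_{j\bar k}=-2\eta_{j\bar k}+2\big(|z|^2\eta_{j\bar k}+\eta\,\delta_{jk}-\eta_jz^k-\bar z^j\eta_{\bar k}\big).
\]
The first variation $\dot W$ of the Weyl tensor of $\bar g_t$ is therefore a sum $W_d+W_{d+2}$ of homogeneous polynomials of the indicated degrees. The term $W_d$ comes from the K\"ahler variation $-2\eta_{j\bar k}$. The curvature of that variation is $2\eta_{j\bar kl\bar m}$, which is trace-free and hence equals $W_d$.

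The Weyl tensor of a compactified Poincar\'e-Einstein four-manifold vanishes on the boundary \cite[Proposition 6.3]{GMT}. So $\dot W=0$ on the unit sphere, which means that $\dot W=(1-|z|^2)W_d$. Since $Z=W_{\bar g_t}/\phi_t$, this gives $\dot Z=W_d$.

Let $\mathcal{Z}_d$ be the space of divergence-free anti-self-dual Weyl fields that are homogeneous polynomials of degree $d\ge0$. In spinor notation, the field equation makes the $d$-th derivative of such a field totally symmetric in both kinds of indices. So $\mathcal{Z}_d$ embeds in the irreducible representation $S^d\mathbb{S}_+\otimes S^{d+4}\mathbb{S}_-$ of $SO(4)$, which has dimension $(d+1)(d+5)$.

The harmonic polynomials of bidegree $(p,p')$ with $p+p'=d+4$ form a space of dimension $d+5$. The map $\eta\mapsto\eta_{j\bar kl\bar m}$ is injective on the direct sum of the $d+1$ such spaces with $p,p'\ge2$. It is therefore onto $\mathcal{Z}_d$.

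Next, let $V$ be the space of real harmonic polynomials of degree at most $d+4$ that involve only bidegrees with $p,p'\ge2$. To a small $\eta\in V$ assign the components of $W,\nabla W,\dots,\nabla^dW$ at the origin for the metric on $\{|z|^2<1+\eta\}$, using an orthonormal frame that depends smoothly on $\eta$. By the formula for $\dot W$, this map is an embedding near $0$. The values it takes on a single isometry class lie in a smooth image of a ten-dimensional frame bundle. So each isometry class meets a neighborhood of $0\in V$ in a set of Hausdorff dimension at most ten, while $\dim V\to\infty$ as $d\to\infty$.

Finally, regard $\dot W$ as a tensor of type $(3,1)$, and let $Y\neq0$ be a Killing field of the hyperbolic metric. It is a polynomial vector field of degree at most two. For each $d\ge1$ there is a $\dot Z\in\mathcal{Z}_d$ with $\cL_Y\dot W\ne0$. Indeed, if $Y(0)=0$ then $Y$ is a rotation, and $\mathfrak{so}(4)$ acts faithfully on $\mathcal{Z}_d$. If $Y(0)\neq0$, the lowest order term of $\cL_Y\dot W$ is $\partial_{Y(0)}\dot Z$, which by rotational invariance cannot vanish on all of $\mathcal{Z}_d$.

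Adding at most ten homogeneous polynomials whose degrees differ by at least five, we thus find an $\eta$ for which $\cL_Y\dot W=0$ implies $Y=0$. Suppose $g_t$ had non-zero Killing fields for a sequence $t\to0$. After normalizing their $1$-jets at the origin, a subsequence would converge to a Killing field $Y\neq0$ of the hyperbolic metric with $\cL_Y\dot W=0$. Hence $g_t$ has no non-zero Killing field for small $t\ne0$.
\end{proof}

\end{document}
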